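# Strong identifiability and point identification in short panels with fixed effects

Claude

*Autonomous unpublished manuscript*

**Abstract.** A panel model with fixed effects is a mixture of regressions whose mixing distribution may depend arbitrarily on the covariates. We determine when its common parameter is point identified from bounded covariates and finitely many periods. The answer covers static and first-order dynamic models with finitely many outcomes, an analytic kernel, and fixed effects of any dimension. Identification holds if and only if the polynomial identities satisfied by the one-period kernel and its covariate derivatives isolate the true parameter. In that case we prove an inverse bound and a polynomial rate of estimation. For binary choice, one panel length identifies every nonzero slope exactly when the link solves an algebraic differential equation that is not preserved by rescaling. This settles, for analytic links, a question of Davezies, D'Haultfœuille and Mugnier. We also construct links that identify no nonzero slope at any panel length, and we identify the dynamic multinomial probit model with unknown error covariance.

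## 1 Introduction

Panel data allow one to separate the effect of a covariate from permanent differences between units. The usual device is a unit-specific parameter, the fixed effect, whose distribution given the covariates is unrestricted. When the response is discrete and the number of periods $T$ is finite, a change in this distribution may mimic a change in the parameter of interest. No number of units can then recover the parameter.

Much is known about logistic kernels. Rasch [22] eliminated the fixed effect from the static logit model by conditioning. Functional differencing [3] searches more generally for moment conditions free of the fixed effect, and such conditions exist in dynamic binary and multinomial logit models [17, 8]. Chamberlain [5] proved that with two periods, a time dummy and bounded regressors, the logistic is the only binary link that always gives point identification. Davezies, D'Haultfœuille and Mugnier [9] showed that this fails for $T\ge3$, using a family of generalized logistic links, and asked whether their family is the only one that permits point identification. Johnson [18] found a necessary condition: the outcome probabilities must obey a linear restriction at some covariate value. In a static model it holds automatically once two periods can have equal covariates. For other kernels, the literature computes or bounds identified sets [16, 7, 4], uses approximate moment conditions [10], or identifies slopes only up to scale [20]. We know of no necessary and sufficient condition that decides whether some finite $T$ is enough.

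In this paper we give such a condition. Write $\xi=(y_0,x_1,\dots,x_T)$ for the initial outcome and the covariate path, and consider the model

$$
P_{\theta,G}(y_1,\dots,y_T\mid\xi)=\int\prod_{t=1}^T f(y_t\mid y_{t-1},x_t,\theta,\alpha)\,G(d\alpha\mid\xi). \tag{1}
$$

The kernel $f$ is known, $\theta$ is the common parameter, and $G$ is an unknown conditional distribution. The model is static if $f$ does not depend on $y_{t-1}$.

Our approach comes from the theory of finite regression mixtures of Do, Do and Nguyen [11], which builds on Chen's strong identifiability [6]. They study the identities that link a conditional kernel with its derivatives. From the absence of such identities they derive an *inverse bound*, a lower bound on the expected total variation distance in terms of the parameters, and from it a rate of estimation.

In model (1) the identities play the opposite role, because the mixing distribution is now a nuisance. Linear independence is what allows $G$ to absorb a change in $\theta$, whereas an identity survives integration against every $G$. The relevant identities are also of a different kind. They involve derivatives in the covariate, and they are polynomial, since repeated periods multiply kernels. We show that they account for all point identification in finite panels.

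Several ingredients have precedents. Units with nearly equal covariates in different periods are used in [15, 14]. Eliminating unobserved states to obtain differential equations is standard in the identification of dynamical systems [19]. Noetherian arguments were brought to mixture models in [1].

There are three contributions. First, we prove that for all large $T$ the identified set coincides, near the true parameter, with an analytic set determined by the one-period kernel. This gives the necessary and sufficient condition. Second, we work the condition out for every analytic binary link and for the dynamic multinomial probit model. Third, we show that when it holds, the parameter can be estimated at a polynomial rate, with no smoothness of $G$ in $\xi$.

Section 2 sets out the assumptions. Section 3 contains the identifiability theory and the inverse bound, Section 4 treats estimation, and Section 5 treats the multinomial probit model. Section 6 concludes. The proofs are in the appendices.

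**Notation.** We write $U(\xi,\theta,\alpha)$ for the vector of integrands in (1), indexed by $(y_1,\dots,y_T)$. The expected total variation distance is
$$\bar d(P,P')=\mathbb E_\xi\, d_{TV}\big(P(\cdot\mid\xi),P'(\cdot\mid\xi)\big).$$
"Analytic" means real analytic, $|A|$ is Lebesgue measure, and the constant $C$ may change from line to line.

## 2 Preliminaries

**Panel models.** Outcomes lie in $\mathcal Y=\{0,\dots,J\}$. A covariate $x=(d,w)$ lies in $\mathcal X=\mathcal D\times\mathcal W$, where $\mathcal D$ is finite and $\mathcal W\subset\mathbb R^p$ is compact and convex with nonempty interior. The purely discrete case $p=0$ is allowed. The true value $\theta_0$ is interior to a compact set $\Theta$ in a Euclidean space. The fixed effect lies in a closed set $\mathcal A\subseteq\mathbb R^q$.

- **(A1)** $f$ is positive, and analytic in $(w,\theta,\alpha)$ on $\mathcal W'\times\Theta'\times\mathbb R^q$ for some open sets $\mathcal W'\supset\mathcal W$ and $\Theta'\supset\Theta$.
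- **(A2)** Each derivative $\partial_w^\kappa f$ is bounded on $\mathcal X\times\Theta\times\mathcal A$.
- **(A3)** If $(\theta_n,\alpha_n)\in\Theta\times\mathcal A$, $\alpha\in\mathcal A$, and $f(y\mid s,x,\theta_n,\alpha_n)\to f(y\mid s,x,\theta_0,\alpha)$ uniformly in $(y,s,x)$, then $(\theta_n,\alpha_n)\to(\theta_0,\alpha)$.

Condition (A3) says that one unit observed forever would reveal $(\theta_0,\alpha)$. If $\mathcal A$ is compact, then (A2) is automatic and (A3) follows from injectivity of the parametrization.

**Designs and identified sets.** Fix a closed ball $A\subset\mathcal A$ of positive radius and a number $0<g_0\le1/|A|$. We impose the following on the true data distribution.

- **(B1)** There are $c_0,\nu>0$ such that, for every path in $\mathcal X^T$ and every $\eta\in(0,1]$, the following event has probability at least $c_0\eta^\nu$: the initial outcome is $0$, the discrete covariates agree with the path, and the continuous covariates are within $\eta$ of it.
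- **(B2)** $G_0(d\alpha\mid\xi)\ge g_0\,1_A(\alpha)\,d\alpha$ for all $\xi$.

In a static model we set $y_0=0$. Then (B1) holds if the covariate path has a density bounded below on $\mathcal X^T$. The *identified set* is
$$\Theta_T=\{\theta\in\Theta:\ \bar d(P_{\theta,G},P_{\theta_0,G_0})=0\text{ for some }G\},$$
where $G$ is any conditional distribution on $\mathcal A$. We call $\theta_0$ *finitely identifiable* if there is a $T$ such that $\Theta_T=\{\theta_0\}$ whenever (B1) and (B2) hold.

**A basic inequality.** Although $G$ may be discontinuous in $\xi$, closeness in $\bar d$ can be transferred to any single path.

**Lemma 2.1.** *Assume (A2), (B1) and (B2), and let $\bar d(P_{\theta,G},P_{\theta_0,G_0})\le\delta$ with $\delta\in(0,1]$. For every $\xi\in\{0\}\times\mathcal X^T$ there are probability measures $\bar G$ and $\bar G_0\ge g_01_A\,d\alpha$ on $\mathcal A$ such that*
$$d_{TV}\Big(\int U(\xi,\theta,\alpha)\,d\bar G,\ \int U(\xi,\theta_0,\alpha)\,d\bar G_0\Big)\le C\delta^{1/(1+\nu)}.$$
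*The constant $C$ does not depend on $\xi,\theta,G,G_0$ or $\delta$.*

## 3 Strong identifiability and inverse bounds for panel models

### 3.1 A necessary and sufficient condition

A *jet polynomial* $Q$ is a polynomial with constant real coefficients in finitely many of the quantities
$$\partial_w^\kappa f(y\mid s,x,\theta,\alpha),\qquad y,s\in\mathcal Y,\quad x\in\mathcal X,\quad |\kappa|\ge0 .$$
We write $Q(\theta,\alpha)$ for its value. The values $x$ that occur are its *base points*. Its *size* is the largest of its degree, its order of differentiation and its number of base points.

**Definition 3.1.** A jet polynomial $Q$ is a *relation at* $\theta$ if $Q(\theta,\alpha)=0$ for all $\alpha$. Let
$$Z=\{\theta\in\Theta:\ \text{every relation at }\theta_0\text{ is a relation at }\theta\}.$$
We call $\theta_0$ *strongly identifiable* if it is an isolated point of $Z$.

The set $Z$ does not involve $T$, $G_0$, or the law of the covariates beyond the set $\mathcal X$. For the logit kernel $f=1/(1+e^{-\beta w-\alpha})$, the single relation $\partial_wf-\beta_0f(1-f)$ gives $Z=\{\beta_0\}$.

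**Theorem 3.1.** *Assume (A1)–(A3).*

*(a) For every neighborhood $V$ of $\theta_0$ there is a $T_0$ such that, for all $T\ge T_0$ and under (B1)–(B2),*
$$\Theta_T\subseteq Z\cap V.$$

*(b) For every $T$ and every compact $K$ with $A\subseteq K\subseteq\mathcal A$, there is a neighborhood $V_T$ of $\theta_0$ such that*
$$Z\cap V_T\subseteq\Theta_T$$
*for every law of $\xi$ and every $G_0$ that satisfies (B2) and is supported in $K$.*

*In particular, $\theta_0$ is finitely identifiable if and only if it is strongly identifiable.*

Thus additional periods shrink the identified set, but after finitely many periods they no longer change it locally. The number $T_0$ may depend on $A$ and $g_0$. The criterion does not.

Part (a) uses the following lemma, which says that every jet polynomial is observable up to a positive weight.

**Lemma 3.1.** *Assume (A1)–(A2) and let $Q$ be a jet polynomial. There are constants $C,\lambda$, a bounded continuous function $\omega(\theta,\alpha)>0$, and an integer $T_Q$ depending only on $J$, $p$ and the size of $Q$, with the following property. For each $h\in(0,1]$ there are a path $\xi_h\in\{0\}\times\mathcal X^{T_Q}$ and a statistic $m_h:\mathcal Y^{T_Q}\to\mathbb R$ such that $|m_h|\le Ch^{-\lambda}$ and*
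$$\big|\langle m_h,U(\xi_h,\theta,\alpha)\rangle-\omega(\theta,\alpha)Q(\theta,\alpha)\big|\le Ch\qquad\text{on }\Theta\times\mathcal A .$$
*If $Q$ contains no derivatives, the error can be taken to be zero.*

**Remark 3.1.** With discrete covariates, every relation therefore yields an exact moment condition in the sense of [3]. Conversely, every such moment condition is a relation. In that case $\theta_0$ is finitely identifiable exactly when each nearby $\theta\neq\theta_0$ violates a moment condition that is valid at $\theta_0$.

### 3.2 Characterization for binary choice

Consider the static model $f(1\mid w,\beta,\alpha)=F(w^\top\beta+\alpha)$, with $\mathcal X=\mathcal W$, $p\ge1$, $\mathcal A=\mathbb R$, and $\Theta$ a ball centered at the origin. A *link* is an analytic distribution function $F$ with $F'>0$, each of whose derivatives is bounded. Conditions (A1)–(A3) hold for every link. Put $F_c(a)=F(ca)$.

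**Definition 3.2.** An *equation of span* $L\ge0$ is an identity
$$P\big((F^{(j)}(a+v_i))_{0\le j\le r,\ 1\le i\le m}\big)=0\quad\text{for all }a\in\mathbb R,$$
where $P$ is a real polynomial and $v_1,\dots,v_m\in[0,L]$. The link $F$ is *$L$-rigid* if it satisfies an equation of span $L$ that fails for $F_c$ for some $c>0$.

An equation of span $0$ is an autonomous algebraic differential equation.

**Theorem 3.2.** *Let $F$ be a link.*

*(a) A slope $\beta_0\ne0$ is finitely identifiable if and only if $F$ is $L$-rigid, where $L=\max_{w,\tilde w\in\mathcal W}(w-\tilde w)^\top\beta_0$.*

*(b) If $F$ is $0$-rigid, there is a $T$, depending only on $F$ and $p$, such that $\Theta_T=\{\beta_0\}$ for every $\beta_0\ne0$ under (B1)–(B2).*

*(c) If $F$ is not $0$-rigid, then for every $T$ and every compact $K\supseteq A$ there is an $\eta>0$ with the following property. If $\|\beta_0\|\le\eta$, and $G_0$ satisfies (B2) and is supported in $K$, then $c\beta_0\in\Theta_T$ whenever $|c-1|\le\eta$.*

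Parts (b) and (c) answer the question of [9] for analytic links. The links for which some panel length identifies all nonzero slopes are exactly the $0$-rigid ones. This class is much larger than the generalized logistic family.

**Proposition 3.1.** *A link is $0$-rigid in each of the following cases.*

*(a) The score $g=F''/F'$ and its derivative $g'$ are algebraically dependent. This holds if $g$ is an algebraic function of $a$ or of $e^a$, as for the logistic, normal, Gumbel and Student $t$ laws.*

*(b) $F/(1-F)$ is a finite sum $\sum_kb_ke^{\lambda_ka}$ with $b_k,\lambda_k>0$, as in [9].*

### 3.3 An inverse bound

Strong identifiability has a quantitative form.

**Theorem 3.3.** *Assume (A1)–(A3) and let $\theta_0$ be strongly identifiable. There is a $T_0$ such that, for every $T\ge T_0$ and every design satisfying (B1), there are $c_1>0$ and $r_0\geq 1$ with*
$$\bar d(P_{\theta,G},P_{\theta_0,G_0})\ge c_1\|\theta-\theta_0\|^{r_0} \tag{2}$$
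*for all $\theta\in\Theta$, all $G$, and all $G_0$ satisfying (B2).*

### 3.4 Links that lack strong identifiability

The next examples show that each element of Definition 3.2 matters. Let $\Phi$ and $\Psi$ be the standard normal and Cauchy distribution functions.

**Proposition 3.2.**

*(a) For $\gamma>1$, the link defined by $F'=\{F(1-F)\}^\gamma$ and $F(0)=1/2$ is $0$-rigid if and only if $\gamma$ is rational.*

*(b) Let $F_0$ be the logistic or normal link, and let $\varepsilon\in(0,1]$. Then*
$$F(a)=(1-\varepsilon)F_0(a)+\varepsilon\sum_{k\ge1}2^{-k}\Phi(a/k)\Psi(a/k)$$
*is a link that is not $L$-rigid for any $L$.*

*(c) For small $\varepsilon>0$, the formula*
$$\frac{F(a)}{1-F(a)}=e^a\Big\{1+\varepsilon\sum_{k\ge1}\frac{\cos^k(2\pi a)}{k!}\log\Big(1-\frac{\cos2\pi a}{\cosh2\pi k}\Big)\Big\}$$
*defines a link that is $L$-rigid if and only if $L\ge1$.*

Every link in (a) solves $F(1-F)F''=\gamma(1-2F)F'^2$, so solving an algebraic differential equation is not sufficient. By (b), there are links arbitrarily close to the logit for which no nonzero slope is finitely identifiable, however wide the bounded covariate range is. By (c), identification can begin abruptly when the range of the index reaches a threshold. The cause is an identity between kernels one unit apart, much like the negative binomial identity in [11].

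## 4 Statistical efficiency in short panels

Suppose that $n$ independent units are observed. Set $h=n^{-1/(pT+2)}$. Partition $\mathcal Y\times\mathcal X^T$ into $O(h^{-pT})$ cells $B$ of diameter at most $h$, on each of which the discrete coordinates are constant, and choose $\xi_B\in B$.

Let $\hat P(B)$ be the fraction of units with $\xi\in B$. Let $\hat P(B,\cdot)$ be the vector of fractions of units with $\xi\in B$ and a given outcome path. Define $(\hat\theta_n,\hat G)$ as a measurable minimizer, to within $1/n$, of
$$M_n(\theta,G)=\sum_B\Big\|\hat P(B,\cdot)-\hat P(B)\int U(\xi_B,\theta,\alpha)\,G_B(d\alpha)\Big\|_1$$
over $\theta\in\Theta$ and probability measures $G_B$ on $\mathcal A$.

**Theorem 4.1.** *In the setting of Theorem 3.3, uniformly over $G_0$ satisfying (B2),*
$$\mathbb E\|\hat\theta_n-\theta_0\|\le Cn^{-1/\{r_0(pT+2)\}}.$$

Together with Theorem 3.1, this leaves two possibilities. Either a fixed panel length gives a polynomial rate, or identification fails at every panel length.

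## 5 Illustration: dynamic multinomial probit

Alternative $0$ has utility zero. Given the previous choice $s$, alternative $j\in\{1,\dots,J\}$ has utility $u_j+\epsilon_j$, where
$$u_j=w_j^\top\beta+\gamma_j(s,d)+\alpha_j .$$
The unit chooses the alternative with the highest utility. The errors $\epsilon\sim N(0,\Sigma)$ are independent over time and independent of $(\xi,\alpha)$. Here $w=(w_1,\dots,w_J)\in\mathcal W$ and $\mathcal A=\mathbb R^J$.

The parameter is $\theta=(\beta,\gamma,\Sigma)$, with $\Sigma$ positive definite. We normalize $\Sigma_{11}=1$ and $\gamma(0,d_0)=0$ for one $d_0\in\mathcal D$. The vectors $\gamma(s,d)$ allow arbitrary state dependence and arbitrary effects of the discrete covariate.

**Theorem 5.1.** *There is a $T$, depending only on $J$ and $p$, such that under (B1)–(B2) we have $\Theta_T=\{\theta_0\}$ whenever $\beta_0\ne0$. Theorems 3.3 and 4.1 apply to every such $\theta_0$.*

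The set $\mathcal W$ may be arbitrarily small. In particular, the covariates need not be able to offset the state dependence.

## 6 Conclusion

For analytic kernels, point identification in a finite panel is decided by the polynomial identities of one period. The theory has three limitations. It assumes the same covariate range in every period, which excludes time trends and period dummies. It assumes that the true fixed-effect distribution has an absolutely continuous part. Finally, it does not give the smallest panel length or the best rate, and in the general case our proof gives no explicit bound on $T_0$.

## Appendix A. Proofs of the main results

### A.1 Observable quantities

**Proof of Lemma 2.1.** Let $E$ be the event in (B1) for the path $\xi$ and radius $\eta$. Let $\bar G$ and $\bar G_0$ be the averages of $G$ and $G_0$ conditional on $E$. By (A2), replacing a path in $E$ by $\xi$ changes $U$ by at most $C\eta$, uniformly in $(\theta,\alpha)$. The expected total variation distance conditional on $E$ is at most $\delta/(c_0\eta^\nu)$. By convexity, the distance in the lemma is at most $C(\eta+\delta\eta^{-\nu})$. Take $\eta=\delta^{1/(1+\nu)}$. ∎

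**Proof of Lemma 3.1.** We suppress $(\theta,\alpha)$. Let $Q$ have degree $e$ and order $r$.

*Step 1 (Removing derivatives).* Choose $\binom{p+r}{r}$ points $w^i\in\mathcal W$ such that a polynomial of degree at most $r$ is determined by its values there. For a base point $(d,w)$, the nodes $w+h(w^i-w)$ lie in $\mathcal W$ by convexity. Taylor's theorem and (A2) give constants $b_{\kappa i}$, independent of $h$, such that for $|\kappa|\le r$,
$$\partial_w^\kappa f(y\mid s,(d,w))=h^{-|\kappa|}\sum_ib_{\kappa i}\,f\big(y\mid s,(d,w+h(w^i-w))\big)+O(h), \tag{3}$$
uniformly in $(\theta,\alpha)$. Substituting (3) in $Q$ gives a polynomial $Q_h$ in values of $f$ at the nodes. It has degree at most $e$ and coefficients $O(h^{-re})$, and $|Q_h-Q|\le Ch$. If $r=0$, take the base points as nodes and $Q_h=Q$.

Make a list $(s_k,x_k)_{k\le N}$ that contains each pair of a state and a node $e$ times. Assign the factors of each monomial to distinct entries of the list, and use $\sum_yf(y\mid s,x)=1$ for the remaining entries. This gives
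$$Q_h=\sum_{u\in\mathcal Y^N}\mu_h(u)\prod_{k=1}^Nf(u_k\mid s_k,x_k),\qquad|\mu_h|\le Ch^{-re}.$$

*Step 2 (Closed walks).* Fix $x_*\in\mathcal X$ and put $\Pi_{sy}=f(y\mid s,x_*)$. The weight of a walk on $\mathcal Y$ is the product of the $\Pi_{sy}$ along it. Let $\mathcal L$ be the linear span of the weights of walks from $0$ to $0$, viewed as functions of the stochastic matrix $\Pi$. Concatenation shows that $\mathcal L$ is closed under products. Each element of $\mathcal L$ is the expectation of a statistic of a sufficiently long $\Pi$-chain started at $0$. Indeed, one replaces each weight by the indicator that the chain begins with that walk.

Let $\Pi^-$ be $\Pi$ with row and column $0$ deleted, and set
$$\Delta=\det(I-\Pi^-),\qquad\tau=\prod_{y\in\mathcal Y}\Pi_{0y}\Pi_{y0}.$$
The row sums of $\Pi^-$ are below one, so $\Delta>0$. We claim that $\Pi_{0y}\Delta\tau\in\mathcal L$ for every $y$.

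The Leibniz formula writes $\Delta$ as a signed sum of products of cycle weights, and so the same is true of $\Pi_{00}\Delta$. For $y\ne0$, apply Cramer's rule to $(I-\Pi^-)\mathbf 1=(\Pi_{s0})_{s\neq0}$. It shows that $\Delta$ equals the determinant of $I-\Pi^-$ with column $y$ replaced by $(\Pi_{s0})_{s\ne0}$. Up to sign, each monomial of this determinant is the weight of a path from $y$ to $0$ times cycle weights. Hence $\Pi_{0y}\Delta$ is again a signed sum of products of cycle weights. Now $\tau$ is the weight of a closed walk through all states, and any cycles can be spliced into that walk. The claim follows.

Consequently
$$\ell_y=\Pi_{0y}\Delta\tau\prod_{s\ne y}\Pi_{0s}\Pi_{s0}\in\mathcal L,\qquad\Pi_{y0}\,\ell_y=\Delta\tau^2\quad\text{for every }y .$$

*Step 3 (The statistic).* Let $\xi_h$ start in state $0$. Its covariates are the triples $(x_*,x_k,x_*)$ for $k\le N$, followed by a final stretch at $x_*$. For $u\in\mathcal Y^N$, let $E_u$ be the event that the outcomes in the $k$th triple are $(s_k,u_k,0)$ for every $k$. Its probability is
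$$\prod_k\Pi_{0s_k}\,f(u_k\mid s_k,x_k)\,\Pi_{u_k0}.$$
By Step 2 there is a statistic $S_u$ of the final stretch whose expectation, from state $0$, is $\prod_k\ell_{u_k}$. The required length and the bound on $S_u$ depend only on $J$ and $N$.

Put $m_h=\sum_u\mu_h(u)1_{E_u}S_u$. By the Markov property its expectation is $\omega Q_h$, where $\omega=(\Delta\tau^2)^N\prod_k\Pi_{0s_k}$. This function is positive, bounded, continuous and independent of $h$. ∎

The two lemmas yield a direct way to exclude a parameter value.

**Lemma A.1.** *Assume (A1), (A2), (B1) and (B2). Suppose that $Q(\theta,\cdot)\le0\le Q(\theta_0,\cdot)$ on $\mathcal A$ and $Q(\theta_0,\cdot)\not\equiv0$. Then $\theta\notin\Theta_T$ for all $T\ge T_Q$.*

**Proof.** Suppose that $\theta\in\Theta_T$. Extend $\xi_h$ arbitrarily to length $T$. For all $h,\delta\in(0,1]$, Lemmas 2.1 and 3.1 give
$$g_0\int_A(\omega Q)(\theta_0,\alpha)\,d\alpha\le\int(\omega Q)(\theta_0,\cdot)\,d\bar G_0-\int(\omega Q)(\theta,\cdot)\,d\bar G\le C\big(h+h^{-\lambda}\delta^{1/(1+\nu)}\big).$$
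The left side is positive by analyticity. Letting $\delta\to0$ and then $h\to0$ gives a contradiction. ∎

### A.2 A division lemma

We use three classical facts.

- **(F1)** The ring $\mathcal O$ of analytic germs at a point is local and Noetherian [21]. If $\mathfrak m$ is its maximal ideal, every submodule $M\subseteq\mathcal O^m$ satisfies $\bigcap_k(M+\mathfrak m^k\mathcal O^m)=M$. This is Krull's intersection theorem [12].
- **(F2)** The ring of functions analytic on a neighborhood of a closed cube is Noetherian [13].
- **(F3)** If $\varphi$ is analytic and has an isolated zero at $\theta_0$, then $|\varphi(\theta)|\ge c\|\theta-\theta_0\|^l$ near $\theta_0$ for some $c,l>0$. This is Łojasiewicz's inequality [2].

**Lemma A.2.** *Let $H(u,z)\in\mathbb R^m$ be analytic near $(u_0,z_0)$, and let $S$ be any set of values of $z$. Let $\mathcal N$ be the module generated by germs $n_1,\dots,n_k\in\mathcal O_{u_0}^m$. Suppose that*
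$$H(\cdot,z)\in\mathcal N+\mathfrak m_{u_0}^l\mathcal O_{u_0}^m$$
*for all $l$ and all $z\in S$ in a neighborhood of $z_0$. Then there are analytic functions $b_i$ such that*
$$H(u,z)=\sum_ib_i(u,z)\,n_i(u)\qquad\text{for all }(u,z)\text{ near }(u_0,z_0)\text{ with }z\in S .$$

**Proof.** Let $\mathcal O$ be the ring of germs at $(u_0,z_0)$, with maximal ideal $\mathfrak m$. Let $\mathfrak a$ be the set of germs in $z$ that vanish on $S$ near $z_0$. Put $M=\sum_i\mathcal On_i+\mathfrak a\mathcal O^m$.

Fix $l$. The space $\mathcal O_{u_0}^m/\mathfrak m_{u_0}^l\mathcal O_{u_0}^m$ has finite dimension. Choose a basis of the image of $\mathcal N$ in it, and complete it to a basis of the whole space. The coordinates of $H(\cdot,z)$ are analytic in $z$, and those along the added vectors belong to $\mathfrak a$. Hence $H\in M+\mathfrak m^l\mathcal O^m$. Since $l$ is arbitrary, (F1) gives $H\in M$. Restricting to $z\in S$ proves the lemma. ∎

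### A.3 Necessity of strong identifiability

The difficulty is that the span of the vectors $U(\xi,\theta_0,\alpha)$ can lose dimension at special paths $\xi$. The correction to $G_0$ must remain uniformly small near those paths.

For a path $\xi^*$, let $Z(\xi^*)\supseteq Z$ be the set of $\theta$ that satisfy all relations at $\theta_0$ whose base points occur in $\xi^*$.

**Lemma A.3.** *Assume (A1). Fix $\xi^*$ and a compact $K\supseteq A$. There are neighborhoods of $\xi^*$ and $\theta_0$ with the following property. For $\xi$ in the first, $\theta\in Z(\xi^*)$ in the second, and any probability measure $\mu\ge g_01_A\,d\alpha$ on $K$, there is a probability measure $\mu'$ on $K$ such that*
$$\int U(\xi,\theta,\alpha)\,d\mu'=\int U(\xi,\theta_0,\alpha)\,d\mu .$$
*The measure $\mu'$ depends measurably on $(\xi,\mu)$.*

**Proof.** We keep the discrete coordinates of $\xi$ fixed and take germs at $\xi^*$ in the continuous ones.

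*Step 1 (Generators).* Let $\mathcal N$ be the module generated by the germs
$$n_g(\xi)=\int_AU(\xi,\theta_0,\alpha)g(\alpha)\,d\alpha,$$
where $g$ ranges over measurable functions with $|g|\le1$. By (F1), finitely many of them, $n_{g_1},\dots,n_{g_k}$, generate $\mathcal N$.

*Step 2 (Division).* Let $\ell$ be a linear functional on Taylor polynomials at $\xi^*$ of degree below $l$, and suppose that $\ell$ annihilates $\mathcal N$. Then $R(\theta,\alpha)=\ell(U(\cdot,\theta,\alpha))$ is a jet polynomial with base points in $\xi^*$. It satisfies $\int_AR(\theta_0,\alpha)g(\alpha)\,d\alpha=0$ for all $g$. Thus $R(\theta_0,\cdot)$ vanishes on $A$, and by analyticity everywhere. So $R$ is a relation at $\theta_0$, and it vanishes on $S=Z(\xi^*)\times\mathbb R^q$.

Since $\ell$ and $l$ were arbitrary, Lemma A.2 applies with $u=\xi$ and $z=(\theta,\alpha)$, at every point $(\xi^*,\theta_0,\alpha^*)$ with $\alpha^*\in K$. Cover $K$ by finitely many of the resulting neighborhoods, and subtract the representation at $\theta$ from the one at $\theta_0$. We obtain measurable functions $e_i$ such that
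$$U(\xi,\theta_0,\alpha)-U(\xi,\theta,\alpha)=\sum_ie_i(\xi,\theta,\alpha)\,n_{g_i}(\xi),\qquad|e_i|\le C\|\theta-\theta_0\|, \tag{4}$$
for all $\alpha\in K$, all $\xi$ near $\xi^*$, and all $\theta\in Z(\xi^*)$ near $\theta_0$.

*Step 3 (Correcting the mixing measure).* For a finite signed measure $\sigma$ on $K$, define
$$\mathcal S\sigma=\sum_i\Big(\int e_i(\xi,\theta,\cdot)\,d\sigma\Big)g_i1_A\,d\alpha .$$
By (4),
$$\int U(\xi,\theta,\cdot)\,d\sigma=\int U(\xi,\theta_0,\cdot)\,d(\sigma-\mathcal S\sigma).$$
The measure $\mathcal S\sigma$ has a density on $A$ bounded by $C\|\theta-\theta_0\|\,|\sigma|(K)$. For $\theta$ close to $\theta_0$, the series $\mu'=\sum_{j\ge0}\mathcal S^j\mu$ therefore converges, and $\mu'-\mu$ has a density on $A$ bounded in absolute value by $g_0$. Hence $\mu'\ge0$.

Since $\mu'-\mathcal S\mu'=\mu$, the required identity holds. Summing its coordinates shows that $\mu'$ has mass one. The series also gives measurability. ∎

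**Proof of Theorem 3.1(b).** Cover the compact set $\mathcal Y\times\mathcal X^T$ by finitely many neighborhoods from Lemma A.3. Let $V_T$ be the intersection of the corresponding neighborhoods of $\theta_0$. For $\theta\in Z\cap V_T$, take $\mu=G_0(\cdot\mid\xi)$ and set $G(\cdot\mid\xi)=\mu'$, using the first neighborhood that contains $\xi$. Then $P_{\theta,G}=P_{\theta_0,G_0}$. ∎

### A.4 Sufficiency, the inverse bound and the rate

**Proof of Theorems 3.1(a) and 3.3.** A competing mixing measure could try to satisfy a relation by concentrating on its zero set. Steps 1 and 2 rule this out.

*Step 1 (One relation suffices).* Take a closed cube in $\Theta$ centered at $\theta_0$. Apply (F2) to the ideal generated by the functions $Q(\cdot,\alpha)$, where $Q$ is a relation at $\theta_0$ and $\alpha\in\mathbb R^q$. It follows that finitely many relations define $Z$ in the cube. Let $R$ be the sum of their squares. Then $R\ge0$, and for $\theta$ in the cube, $R(\theta,\cdot)\equiv0$ if and only if $\theta\in Z$.

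By (F1), choose $\alpha_1,\dots,\alpha_k\in\operatorname{int}A$ such that the germs $R(\cdot,\alpha_j)$ at $\theta_0$ generate the same ideal as all the germs $R(\cdot,\alpha)$ with $\alpha\in\operatorname{int}A$. Put
$$\rho(\theta)=\max_jR(\theta,\alpha_j),\qquad B_j=\{(\theta,\alpha):\|\theta-\theta_0\|\le\epsilon,\ \|\alpha-\alpha_j\|\le\epsilon\}.$$
Lemma A.2, with $u=\theta$ and $z=\alpha$, writes $R(\theta,\alpha)$ near each $(\theta_0,\alpha_j)$ as a combination of the $R(\theta,\alpha_i)$ with analytic coefficients. For small $\epsilon$ we therefore have
$$|R(\theta,\alpha)-R(\theta,\alpha_j)|\le C\|\alpha-\alpha_j\|\,\rho(\theta)\le\rho(\theta)/2\quad\text{on }B_j .$$
We also require that $B_j\subset\Theta\times A$, and that the $\epsilon$-ball around $\theta_0$ lie in $V$ and in the cube. For $\theta$ in this ball:

1. If $\rho(\theta)=0$, then $R(\theta,\cdot)$ vanishes on a ball, and so $\theta\in Z$.
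2. If $j$ attains the maximum in $\rho(\theta)$, then $R(\theta,\alpha)\ge\rho(\theta)/2$ whenever $(\theta,\alpha)\in B_j$.

*Step 2 (Tests for the fixed effect).* Write $f_j=f(\cdot\mid\cdot,\cdot,\theta_0,\alpha_j)$. By (A3) and (A2), there are $\sigma>0$ and a finite set $\mathcal X_0\subset\mathcal X$ such that, for each $j$ and all $(\theta,\alpha)\in(\Theta\times\mathcal A)\setminus B_j$,
$$\max_{y,s\in\mathcal Y,\ x\in\mathcal X_0}|f(y\mid s,x,\theta,\alpha)-f_j(y\mid s,x)|\ge\sigma .$$
Choose balls $A_j\subset A$ around $\alpha_j$ such that this maximum is at most $\sigma/4$ on $\{\theta_0\}\times A_j$. Choose $\pi_0>0$ with $f\ge2\pi_0$ on $\{\theta_0\}\times A$. Put $b=g_0\min_j|A_j|$.

Consider a covariate stretch that stays at each $x\in\mathcal X_0$ for $N$ periods. Let $N_{sx}$ count the periods with covariate $x$ and previous outcome $s$. Let $N_{sxy}$ count those among them with outcome $y$. Let $E_j$ be the event that
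$$N_{sx}\ge\pi_0N\quad\text{and}\quad|N_{sxy}/N_{sx}-f_j(y\mid s,x)|\le\sigma/2\qquad\text{for all }s,x,y .$$

Under $(\theta,\alpha)$, the variable $N_{sxy}-f(y\mid s,x,\theta,\alpha)N_{sx}$ is a sum of martingale differences, with variance at most $N$. Outside $B_j$, the event $E_j$ forces one of these variables to be at least $\sigma\pi_0N/2$ in absolute value. It thus has probability at most $4/(\sigma^2\pi_0^2N)$.

On $\{\theta_0\}\times A_j$, the count $N_{sx}$ stochastically dominates a binomial variable with parameters $(N-1,2\pi_0)$. Chebyshev's inequality then shows that the probability of $E_j$ tends to one uniformly.

Fix $N$ so that, from every starting state, $E_j$ has probability at most $b/8$ outside $B_j$ and at least $1/2$ on $\{\theta_0\}\times A_j$.

*Step 3 (Combining the two statistics).* Put $T_0=T_R+N\cdot\#\mathcal X_0$, and let $T\ge T_0$. Suppose that $\bar d(P_{\theta,G},P_{\theta_0,G_0})\le\delta$, where $\delta>0$ is so small that the bound $\zeta=C\delta^{1/(1+\nu)}$ of Lemma 2.1 is at most $b/8$.

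Apply Lemma 3.1 to $R$ with $h=\zeta^{1/(1+\lambda)}$. Continue the path $\xi_h$ by the stretch of Step 2, and then arbitrarily. Let $\bar G$ and $\bar G_0$ be the measures that Lemma 2.1 gives for this path.

Under $(\theta_0,\bar G_0)$, the event $E_j$ has probability at least $b/2$. Under $(\theta,\bar G)$ it therefore has probability at least $3b/8$. By Step 2,
$$\bar G\{\alpha:(\theta,\alpha)\in B_j\}\ge b/4\qquad\text{for every }j .$$
In particular $\|\theta-\theta_0\|\le\epsilon$.

Now $R\ge0$, $R(\theta_0,\cdot)\equiv0$, and $\omega$ is bounded below on the compact sets $B_j$. Property 2 and the statistic $m_h$ give
$$\rho(\theta)\le C\int(\omega R)(\theta,\cdot)\,d\bar G\le C(h+h^{-\lambda}\zeta)\le C\delta^{1/\{(1+\nu)(1+\lambda)\}}. \tag{5}$$

If $\theta\in\Theta_T$, then $\delta$ may be arbitrarily small. Hence $\rho(\theta)=0$, and $\theta\in Z\cap V$ by property 1. This proves Theorem 3.1(a).

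If $\theta_0$ is strongly identifiable, choose $V$ with $Z\cap V=\{\theta_0\}$. The analytic function $\sum_jR(\theta,\alpha_j)$ then vanishes in the closed $\epsilon$-ball only at $\theta_0$. By (F3) and compactness, $\rho(\theta)\ge c\|\theta-\theta_0\|^l$ on that ball, and we may take $l\ge1$. With (5), this proves (2) with $r_0=l(1+\nu)(1+\lambda)$ whenever $\bar d$ is below a fixed threshold. Above the threshold, (2) holds with a smaller constant because $\Theta$ is bounded. ∎

**Proof of Theorem 4.1.** Let $G_0^h$ be the average of $G_0$ over each cell. It satisfies (B2). Let $e_n$ be the $\ell^1$ distance between the empirical and true joint laws of the cell and the outcome path. By the Cauchy–Schwarz inequality,
$$\mathbb Ee_n\le C(nh^{pT})^{-1/2}=Ch .$$
By (A2), for every $\theta$ and every $G$ that is constant on cells,
$$\big|M_n(\theta,G)-2\bar d(P_{\theta,G},P_{\theta_0,G_0^h})\big|\le2e_n+Ch .$$
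Comparing $(\hat\theta_n,\hat G)$ with $(\theta_0,G_0^h)$ gives $\mathbb E\,\bar d(P_{\hat\theta_n,\hat G},P_{\theta_0,G_0^h})\le Ch$. Apply (2) with $G_0^h$ in place of $G_0$, and then Jensen's inequality. ∎

## Appendix B. Proofs of the remaining results

### B.1 Binary choice

**Proof of Theorem 3.2.** (a) The relations $\beta_{0k}\partial_{w_j}f-\beta_{0j}\partial_{w_k}f$ force every element of $Z$ to be a multiple $c\beta_0$. For $c>0$, put $a=\alpha/c$ and $v=w^\top\beta_0$. Then
$$\partial_w^\kappa f(1\mid w,c\beta_0,\alpha)=\beta_0^\kappa\,F_c^{(|\kappa|)}(a+v).$$
Here $v$ ranges over an interval of length $L$, and in every order some $\beta_0^\kappa$ is nonzero. Hence $c\beta_0\in\Theta$ belongs to $Z$ if and only if $F_c$ satisfies every equation of span $L$ that $F$ satisfies.

If $F$ is not $L$-rigid, then $\beta_0$ is not isolated in $Z$. If it is $L$-rigid, some equation of $F$ fails for some $F_c$ at some point $a$. The left side of that equation at $a$ is a nonzero analytic function of $c>0$, so its zero at $c=1$ is isolated. Theorem 3.1 completes the proof.

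(b) For an equation $P$ of span $0$ satisfied by $F$, put
$$P^c(z_0,\dots,z_r)=P(z_0,cz_1,\dots,c^rz_r).$$
Then $F_c$ satisfies $P$ if and only if $F$ satisfies $P^c$. Since $P^c$ is polynomial in $c$, the set $E_P$ of such $c>0$ is either finite or all of $(0,\infty)$.

By rigidity, $E=\bigcap_PE_P$ is finite, and finitely many $P$ suffice in the intersection. The set $E$ is closed under multiplication, because $(P^c)^{c'}=P^{cc'}$. Hence $E=\{1\}$. Summing the squares of these finitely many $P$ gives one nonnegative polynomial $P_*$ whose equation holds for $F$ and fails for every $F_c$ with $c\ne1$.

Let $\beta\ne\beta_0$. Write $f=f(1\mid w,\cdot,\cdot)$ at one fixed $w$, and let $\partial_e$ denote the derivative in $w$ along a vector $e$.

- If $\beta$ is not a positive multiple of $\beta_0$, choose $e$ with $e^\top\beta\le0<e^\top\beta_0$, and take $Q=\partial_ef$.
- If $\beta_0=c\beta$ with $c>0$, choose $e$ with $e^\top\beta=1$, and take $Q=P_*(f,\partial_ef,\dots,\partial_e^rf)$.

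In both cases $Q$ satisfies the hypotheses of Lemma A.1, and its size is bounded in terms of $F$.

(c) Regard $v\in[-1,1]$ as the covariate and $c$ as the parameter in the kernel $F(cv+\alpha)$, with true value $c=1$. Let $\xi^*$ be the path with all $v_t=0$. The relations based at $0$ are the equations of span $0$, so $Z(\xi^*)$ contains all $c$ near $1$. For small $\beta_0$, every index path $(w_t^\top\beta_0)_{t\le T}$ lies in the neighborhood of $\xi^*$ given by Lemma A.3. Apply that lemma with $\mu=G_0(\cdot\mid\xi)$. ∎

**Proof of Proposition 3.1.** (a) Let $P(g,g')=0$ with $P\ne0$. Multiplying by a power of $F'$ gives an equation of span $0$. If every $F_c$ satisfied it, then $P(cg(a),c^2g'(a))=0$ for all $a$ and all $c>0$.

The map $(c,a)\mapsto(cg,c^2g')$ has Jacobian $c^2(gg''-2g'^2)$. At a mode of $F'$, the function $g$ has a zero of some finite order $k\ge1$. There the leading coefficient of $gg''-2g'^2$ is a nonzero multiple of $k(k-1)-2k^2\neq0$. So the image of the map contains an open set, which forces $P=0$, a contradiction.

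(b) The odds $H=F/(1-F)$ satisfy $\prod_k(d/da-\lambda_k)H=0$, whereas $H(ca)$ does not for $c>1$. Clearing denominators gives an equation of span $0$ for $F$. ∎

**Proof of Proposition 3.2.** (a) By induction, for $j\ge1$ the derivative $F^{(j)}$ equals $\{F(1-F)\}^{j(\gamma-1)+1}$ times a polynomial in $F$. Thus $F$ is a link. If $\gamma=m/k$, the equation $F'^k=\{F(1-F)\}^m$ fails for $F_c$ when $c\ne1$.

Let $\gamma$ be irrational. Group the monomials of any equation of $F$ by their total number $l$ of differentiations. This gives
$$\sum_l\{F(1-F)\}^{l\gamma}\rho_l(F)=0$$
with rational functions $\rho_l$. As $F\to0$, the nonzero terms have distinct orders, so every $\rho_l$ is zero. Rescaling by $c$ multiplies the $l$th term by $c^l$, and therefore preserves the equation.

(b) The series converges locally uniformly on the strip $|\operatorname{Im}a|<1$, and each of its derivatives is bounded on $\mathbb R$. So $F$ is a link. We show that for distinct real $v_1,\dots,v_m$, the functions $F^{(j)}(a+v_l)$ are algebraically independent. Then every equation of $F$ is trivial.

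The function $F(a+v_l)$ continues analytically along every path that avoids the points $\pm ik-v_l$ and the poles of $F_0(a+v_l)$. Indeed, on a compact set the terms with large $k$ are holomorphic and $O(2^{-k})$. The points $ik-v_l$ are distinct for distinct pairs $(k,l)$. Take a loop that winds once around $ik-v_l$ and around no other singular point. It adds $1$ to $\Psi((a+v_l)/k)$ and leaves all other terms of all the translates unchanged.

Suppose that a polynomial $P$ vanishes on the derivatives of order at most $r$ of the functions $F(a+v_l)$. By analytic continuation it also vanishes on those of
$$F(a+v_l)+\sum_{k=1}^{r+1}n_{kl}\,\varphi_k(a+v_l),\qquad\varphi_k(a)=\varepsilon2^{-k}\Phi(a/k),$$
for all integers $n_{kl}$. The resulting expression is polynomial in the $n_{kl}$, so it vanishes for all complex $n_{kl}$.

The $\varphi_k$ are analytic and linearly independent, since their derivatives decay at different rates. Their Wronskian is therefore not identically zero. Choose $a$ so that it is nonzero at every $a+v_l$. As the $n_{kl}$ vary, the arguments of $P$ then take all possible values. Hence $P=0$.

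(c) The series is analytic and $1$-periodic on $\mathbb R$, so $F$ is a link for small $\varepsilon$. Its odds satisfy $H(a+1)=eH(a)$, and $H(2a)$ violates this equation. Thus $F$ is $L$-rigid for $L\ge1$.

If $L<1$, distinct shifts $v_l\in[0,L]$ are distinct modulo $1$. The branch sets $\pm ik-v_l+\mathbb Z$ are then disjoint for distinct pairs $(k,l)$. On a compact set, the terms with large $k$ are holomorphic and $O(C^k/k!)$. A loop around $ik-v_l$ adds $\varphi_k(a+v_l)$ to $H(a+v_l)$, where now
$$\varphi_k(a)=2\pi i\,\varepsilon\,e^a\cos^k(2\pi a)/k! .$$
These functions are linearly independent. The argument of (b) shows that the $H^{(j)}(a+v_l)$, $j\le r$, are algebraically independent. The $F^{(j)}(a+v_l)$, $j\le r$, are equally many and generate the same field, so they are algebraically independent too. ∎

### B.2 Multinomial probit

**Proof of Theorem 5.1.** The choice probabilities are Gaussian measures of fixed cones with nonempty interior, so (A1) and (A2) hold. Relabel the regressors so that $\beta_{01}\ne0$. Fix one $w\in\mathcal W$, and write $\partial_{jk}$ for the derivative in the $k$th coordinate of $w_j$.

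We have $f(0\mid s,(d,w))=\Phi_\Sigma(-u)$, where $\Phi_\Sigma$ is the distribution function of $N(0,\Sigma)$ and $\phi_\Sigma$ is its density. Let $\theta\ne\theta_0$. If $\beta_1\beta_{01}\le0$, then Lemma A.1 applies to $Q=-\beta_{01}\partial_{11}f(0\mid0,(d_0,w))$.

Now suppose that $\beta_1\beta_{01}>0$. The derivative
$$g_{s,d}=\partial_{11}\partial_{21}\cdots\partial_{J1}f(0\mid s,(d,w))=(-\beta_1)^J\phi_\Sigma(u)$$
never vanishes, under either $\theta$ or $\theta_0$. Writing $g=g_{0,d_0}$, we have
$$\partial_{jk}\partial_{j'1}\log|g|=-\beta_k\beta_1(\Sigma^{-1})_{jj'},\qquad\partial_{j1}\log|g_{s,d}|-\partial_{j1}\log|g|=-\beta_1\big(\Sigma^{-1}\gamma(s,d)\big)_j. \tag{6}$$
The right sides do not involve $\alpha$.

Given the sign of $\beta_1$, these right sides determine $\theta$. The matrix $\beta_1^2\Sigma^{-1}$ and the normalization $\Sigma_{11}=1$ give $\beta_1$ and $\Sigma$. The remaining equations then give $\beta$ and $\gamma$. Hence one of the right sides differs between $\theta$ and $\theta_0$.

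Take that equation with its value at $\theta$, multiply it by $g^2$ or $g\,g_{s,d}$ to clear denominators, and let $Q$ be the square of the difference of its two sides. Then $Q(\theta,\cdot)\equiv0$ and $Q(\theta_0,\cdot)>0$. The jet polynomial $Q$ has degree four, order at most $J+2$, and at most two base points. Lemma A.1 gives the first assertion.

It remains to verify (A3). Suppose that the kernels at $(\theta_n,\alpha_n)$ converge uniformly to the kernel at $(\theta_0,\alpha)$. By (3), their derivatives in $w$ converge too. In particular $g$ has a nonzero limit, so $(\alpha_n)$ is bounded. Any limit point $(\theta',\alpha')$ has the same kernel as $(\theta_0,\alpha)$. The sign of $\partial_{11}f$ and (6) give $\theta'=\theta_0$. The identity $\partial_{j1}\log|g|=-\beta_1(\Sigma^{-1}u)_j$ then gives $\alpha'=\alpha$.

Thus (A3) holds. By Theorem 3.1, $\theta_0$ is strongly identifiable, and Theorems 3.3 and 4.1 apply. ∎
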